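# Monotone Planar Circuit Evaluation in Almost Logarithmic Space, With an Application to Path Checking

Claude

*Autonomous unpublished manuscript*

**Abstract.** Monotone planar circuits are the computational core of temporal-logic path checking. We prove that every monotone planar circuit of size $n$ can be evaluated deterministically in space $\log n\cdot 2^{O(\sqrt{\log\log n})}=(\log n)^{1+o(1)}$. For every $\varepsilon>0$, it can also be evaluated in polynomial time and space $O(n^\varepsilon)$. The problem is hard for logarithmic space, and the best published upper bound is $\mathsf{SAC}^2$, which gives space $O(\log^3 n)$. As a consequence, path checking for LTL with past and bounds needs only space $(h+1)(\log n)^{1+o(1)}$ on formulas of Strahler number $h$.

## 1. Introduction

Path checking asks whether a finite trace satisfies a temporal formula. Kuhtz and Finkbeiner [KF12] placed the problem in $\mathsf{AC}^1(\mathsf{logDCFL})$ for LTL with past and bounds, by reducing it to the evaluation of monotone planar circuits. They asked whether these circuits can be evaluated more cheaply, and whether path checking has memory-efficient algorithms. Bundala and Ouaknine [BO14] then showed that the circuits cannot be avoided: evaluating upward layered monotone circuits reduces to LTL path checking.

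The *monotone planar circuit value problem* (MPCVP) is much older. Circuit evaluation remains $\mathsf P$-complete under either restriction alone [Gol77]. Goldschlager [Gol80] combined the two and obtained space $O(\log^2 n)$ for upward stratified circuits. This case was later placed in $\mathsf{logCFL}$ [DC89] and $\mathsf{logDCFL}$ [BLMS99], and the latter bound extends to circuits whose inputs lie on one face [CD06]. The general problem is in $\mathsf{NC}$ [Yan91, DK95], with $\mathsf{SAC}^2$ as the best published bound [LMS09]. The known lower bound is hardness for $\mathsf L$ [CD06].

**Evaluating monotone planar circuits.** We close this gap up to an $o(1)$ term in the exponent of the space bound. The algorithm is a self-reduction with three ingredients.

First, a circuit with few constants can be made small. The wires crossing a cut of the topological order form cyclic words. The boundaries between zeros and ones in these words follow tracks that do not depend on the values. This lets us compress a computation with $s$ constants into a planar circuit with $O(s^4)$ gates.

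Second, suppose that almost all constants enter on $m$ given cuts. We divide them into groups and evaluate each group through a compressed circuit of size $m^{O(1)}$. A planarity argument shows that the number of unresolved constants drops by a factor of $m$.

Third, the constants between the cuts are removed by the same procedure at a finer scale. For $n=m^r$, finishing each scale before starting the next would nest about $r^2$ reductions. We pipeline the scales so that $O(r)$ suffice. The space therefore satisfies $S(n)=O(r)\cdot(\log n+S(n^{O(1/r)}))$.

**Theorem 1.** *MPCVP can be solved deterministically in space $\log n\cdot 2^{O(\sqrt{\log\log n})}$.*

**Theorem 2.** *For every $\varepsilon>0$, MPCVP can be solved deterministically in polynomial time and, simultaneously, space $O(n^\varepsilon)$.*

Circuits are given in the usual way, as topologically ordered lists of gates. No embedding is supplied, and the constants may lie anywhere.

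The special case of disjunctions contains reachability in layered grid graphs [ABC+09]. To our knowledge, no deterministic space bound below Savitch's $O(\log^2 n)$ has been published even for this case. For it, Theorem 2 is due to Chakraborty and Tewari [CT15].

**Path checking.** The *Strahler number* of a literal is $0$, and unary operators do not change it. If the arguments of a binary operator have numbers $i$ and $j$, the result has number $\max(i,j)$ when $i\ne j$, and $i+1$ otherwise. It is at most the binary logarithm of the formula size. The formulas with which [BO14] simulate circuits have Strahler number $1$.

**Theorem 3.** *Path checking for LTL with past and bounds, on inputs of size $n$ whose formula has Strahler number $h$, can be solved in space $(h+1)\log n\cdot 2^{O(\sqrt{\log\log n})}$. For fixed $h$ and $\varepsilon>0$, it can be solved in polynomial time and space $O(n^\varepsilon)$.*

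Several of our tools have precedents. Following intervals of equal values through a circuit underlies [Gol80, DC89, BLMS99]. Partial evaluation by setting the unknowns to $0$ and to $1$ is used in [Kos90, KF12], and recursion on groups of layers in [LMS09]. The triangular networks of Section 3 appear in [BO14]. The number of sources was used as a parameter for planar reachability in [SBV10]. Our pipelining is in the spirit of Cole's merge sort [Col88].

Section 2 fixes conventions, and Section 3 proves the compression lemma. Section 4 introduces partial evaluations and their weight. Section 5 shows how to reduce the weight, and Section 6 derives the three theorems. Section 7 lists what remains open.

## 2. Preliminaries

### 2.1. Circuits

A *circuit* is a list of gates. Each gate is a *source*, labelled $0$ or $1$, or the conjunction or disjunction of one or two earlier gates. Edges are called *wires*. MPCVP asks for the value of the last gate of a circuit whose underlying graph is planar.

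We identify gates with their positions and write $G[\le\tau]$, $G[>\tau]$, and so on for induced subgraphs. Connectivity always ignores directions. It can be decided in logarithmic space [Rei08], and hence a planar embedding can be computed in logarithmic space [AM04].

**Lemma 2.1.** *A planar circuit with $n$ gates can be transformed in logarithmic space into a plane circuit $G$ with gates $1,\dots,N+1$, where $N=O(n)$, such that:*

1. *gate $N$ has the original output value, and gate $N+1$, the* root, *copies it;*
2. *every gate has degree at most three;*
3. *every $G[\le\tau]$ has at most $\log_2N+1$ components.*

*Proof.* Compute an embedding and keep the component of the output. If a gate has outgoing wires on both sides of its two inputs, duplicate both inputs and use one copy of the gate for each side. The four new gates form a cycle, so the drawing stays plane. Now replace fan-out by trees of copy gates.

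Let $L(v)$ be the component of $v$ in $G[\le v]$. These sets form a tree under inclusion. It is binary, since every component of $L(v)-v$ contains a predecessor of $v$. Renumber the gates in postorder, visiting the larger child first. This order is topological, because a wire from $u$ to $v$ implies $u\in L(v)$.

A prefix of the order is a union of connected sets $L(u)$. One belongs to its last gate, and there is one more for each descent into a second, smaller child on the way to that gate. This gives (3). Finally, append the root. ∎

### 2.2. Space-bounded reductions

A *stage* is a logspace transducer that may ask for the values of planar circuits. Each query must be computable in logarithmic space from the input and the current work tape.

If the queries can be answered in space $S$, the stage runs in space $O(\log n+S)$, by recomputing query bits on demand. A stage can read the outputs of other stages in the same way. The space then adds up along a chain of calls.

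### 2.3. Counting in the plane

A *figure* is a connected finite union of arcs in the plane.

**Lemma 2.2.**

(a) *Let disjoint short arcs end at vertices of a connected plane graph $W$. Suppose each arc belongs to one of $s$ pairwise disjoint figures in the complement of $W$. Read around the faces of $W$, the arcs form at most $2s$ maximal consecutive sequences belonging to one figure.*

(b) *If a simple planar bipartite graph has $x$ vertices of degree at least three on one side and $y$ vertices on the other, then $x\le2y$.*

*Proof.* (a) Each figure lies in one face, which is a disc. Two figures cannot alternate $a,b,a,b$ around it. Hence some figure contributes a single sequence. Removing it lowers the count by at most two, and induction applies.

(b) Euler's formula gives $3x\le2(x+y)$. ∎

## 3. Ring Programs

We describe planar computations as operations on cyclic words. A *ring* is a nonempty cyclic sequence of *letters*, which carry values and are separated by *gaps*. A *ring program* maintains a set of rings by the following instructions:

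- *create* a ring of one letter with a given value;
- *duplicate* a letter, giving two adjacent copies;
- *delete* a letter, a ring vanishing with its last letter;
- *combine* the two letters around a gap into their conjunction or disjunction;
- *splice* two rings, by cutting each at a gap and concatenating them.

A program is presented together with the arrangement of its letters after each instruction.

**Lemma 3.1.** *Consider a ring program with $s$ creations. At any time, only $O(s)$ gaps lie between different values. For any letter, a planar circuit with $O(s^4)$ gates that computes its value can be constructed in logarithmic space.*

The length of the program thus does not affect the size of the circuit. The rest of this section proves the lemma.

### 3.1. Tracks

A gap is an *ascent* if the letters before and after it are $0,1$, and a *descent* if they are $1,0$.

A *track* is a token of type A or B that sits in a gap. Duplication leaves tracks in place, and deletion merges two gaps. When two letters are combined by $\vee$, the A-tracks between them move to the gap before the result, and the B-tracks to the gap after it. For $\wedge$ the directions are exchanged. A track ends when its gap is cut or its ring vanishes. This motion is independent of the values and can be followed in logarithmic space.

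Start one track of each type in both gaps formed by each splice. There are fewer than $4s$ tracks. Induction over the instructions gives:

> **(T)** Every ascent holds an A-track that has been in an ascent ever since it started. The same holds for descents and B-tracks.

For example, suppose $x,u,v$ becomes the ascent $x,u\vee v$. Then $x,u$ or $u,v$ was an ascent, and the A-tracks of both gaps arrive in the new one. The other cases are equally direct. This proves the first claim of Lemma 3.1.

Move ascents like A-tracks and descents like B-tracks. An instruction is a *collision* if it takes an ascent and a descent to the same gap. By (T), a collision brings some A-track and some B-track together for the first time.

### 3.2. Windows

Consider a sequence of duplications, deletions and combinations on one ring. Unroll its initial values into a periodic word $(x_i)_{i\in\mathbb Z}$.

Trace each later letter back to two initial positions $\alpha$ and $\beta$. At a disjunction, $\alpha$ follows the second argument and $\beta$ the first. At a conjunction, the roles are exchanged. Both positions are nondecreasing along the unrolled ring. The interval between them is the *window* of the letter.

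**Lemma 3.2.** *If the sequence has no collision, or has only one instruction, every final letter has the value*
$$\bigwedge_{\alpha\le i\le\beta}x_i\quad\text{if }\alpha\le\beta,\qquad\qquad\bigvee_{\beta\le i\le\alpha}x_i\quad\text{otherwise}.\tag{1}$$
*If there is no collision and some window goes twice around the ring, the initial ring is constant.*

*Proof.* The case of one instruction is immediate, so assume there is no collision. Let $A(i)$ and $B(i)$ be the signed numbers of ascents and descents from position $0$ to position $i$. Then $x_i=x_0+A(i)-B(i)$.

We claim that each letter has the value $x_0+A(\alpha)-B(\beta)$, and that across a gap the pair $(A(\alpha),B(\beta))$ increases by $(1,0)$ at an ascent, by $(0,1)$ at a descent, and by $(0,0)$ otherwise.

This holds initially. For $u\vee v$, the expression gives the value of $u$, plus one if $u,v$ is an ascent, which is correct. Conjunction is dual. The increments move and add up as the tracks do. Without a collision no gap receives both kinds, and an increment cannot exceed one because the values are Boolean. This proves the claim.

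If $\alpha\le\beta$, the value is therefore $x_\alpha$ minus the number of descents in the window. Being Boolean, it equals the conjunction in (1), and the window has at most one descent. The other case is dual. Two full turns around a nonconstant ring contain two descents and two ascents, which gives the last statement. ∎

### 3.3. Compression

*Proof of Lemma 3.1.* Truncate the program at the time of the given letter. Call an instruction *critical* if it is a creation, a splice, or brings some A-track and some B-track together for the first time. There are $O(s^2)$ critical instructions.

Cut the program before and after each of them. Apart from creations and splices, this leaves $O(s^2)$ segments to which Lemma 3.2 applies. We allow empty segments, so that a segment precedes every creation or splice and ends the program.

At the end of a segment, mark the gaps that hold a track or are about to be cut. Also mark one gap on every ring that has no mark. This divides the rings into $O(s)$ arcs, each constant by (T). Our circuit has one wire for each arc. A creation adds a source, and a splice only rearranges arcs. It remains to cross a segment.

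Let a ring have $p$ arcs at the start of the segment. Choose one letter in each final arc, and replace its $\alpha$ and $\beta$ by the indices of the unrolled initial arcs that contain them. Formula (1) remains valid for arcs. If some $|\alpha-\beta|\ge2p$, the ring is constant, and we copy one wire.

Otherwise, join the points $(\alpha,\beta)$, in order, by a monotone lattice path with period $(p,p)$. For each integer $\ell$ this path has one point $(i,j)$ with $i+j=\ell$. Put $\delta(\ell)=j-i$. Then $|\delta|\le3p$, and $\delta$ changes by one from $\ell$ to $\ell+1$.

Draw initial arc $i$ at the point $(2i,0)$. For $1\le e\le|\delta(\ell)|$ with $e\equiv\ell\pmod2$, draw at $(\ell,e)$ a gate with inputs $(\ell\pm1,e-1)$. It is a conjunction if $\delta(\ell)>0$ and a disjunction otherwise. Its inputs exist, and they have its type when $e>1$. So it combines exactly the arcs from $(\ell-e)/2$ to $(\ell+e)/2$.

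The values (1) now appear at the tops of their columns, in the correct order. Taking $\ell$ modulo $2p$ gives a plane circuit with $O(p^2)$ gates in an annulus.

Inductively, each ring is computed inside a disc, with its wires on the boundary in cyclic order. A segment surrounds the disc by an annulus, and a splice joins two discs by a band. The circuit is therefore planar and has $O(s^4)$ gates. Its construction follows only a constant number of tracks or letters at a time, so it takes logarithmic space. ∎

We also run ring programs over the values $0<{?}<1$, with $\wedge=\min$ and $\vee=\max$. A letter is *known* if its value is not $?$. Its value is determined by the two Boolean programs that replace every $?$ by $0$ and by $1$, respectively.

## 4. Partial Evaluations

Fix a circuit $G$ as in Lemma 2.1 and an integer $m\ge\log_2N+1$. A *slab* is an interval $\sigma=(a,b]\subseteq[1,N]$ of gates. This section defines partial evaluations of a slab, measures the work they leave undone, and turns that work into a ring program.

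### 4.1. States and their weight

A gate other than a source is *forced* by a set $D$ if the values of its predecessors in $D$ determine its value. Inspecting $\wedge$ and $\vee$ shows:

> **(F)** If $D\subseteq D'$ and $g$ is forced by $D'$ but not by $D$, then $g$ has a predecessor in $D'\setminus D$ with the same value as $g$.

**Definition 4.1.** A *state* of $\sigma=(a,b]$ is a pair $(D,Z)$ with $D\subseteq\sigma$ and $D\subseteq Z\subseteq(a,N]$, together with the values of the gates in $D$, such that:

1. $D$ contains all sources in $\sigma$, and its other gates are forced by $D$;
2. every wire leaving $Z$ starts in $D$.

Thus $D$ is the evaluated part, and $Z\setminus D$ consists of gates that are no longer needed. The componentwise union of a state of $\sigma$ with states of subslabs is again a state of $\sigma$.

The *residual* $R$ is the component of the root in $G-Z$. Every predecessor of a gate of $R$ lies in $R\cup D$.

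Each gate $g\in R\cap\sigma$ that is forced by $D$ receives a *stub*. This is a short final piece of a wire from a gate of $D$ with the value of $g$, and it carries that value. Since degrees are at most three, all wires from $D$ enter $g$ in the same angle of $R$. The choice of wire is therefore immaterial.

A *run* is a maximal cyclically consecutive sequence of stubs of equal value around a face of $R$. The *weight* of the state is its number of runs. We join the stubs of each run by a star inside its face, with different stars disjoint.

**Lemma 4.2.**

(a) *If a state of $\sigma$ has weight $K$, every state of $\sigma$ that includes it has weight at most $2K$.*

(b) *If a state of $(0,N]$ has weight zero, then $N\in D$.*

*Proof.* (a) Let $(D',Z')$ be the larger state, with residual $R'\subseteq R$. For each gate of $R\cap\sigma$ that is forced by $D'$ but not by $D$, choose a predecessor as in (F). This predecessor lies in $R\cap D'$, and it is itself forced by $D'$.

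The chosen wires form a forest of monochromatic trees, whose roots have stubs in the old state. Attach each tree to the star of its root, and omit the gates of $R'$. We obtain at most $K$ disjoint monochromatic figures that avoid $R'$ and contain all its stubs. Apply Lemma 2.2(a).

(b) Otherwise $N\in R$. Follow predecessors in $R$ as long as possible. The last gate is forced by $D$, so it has a stub. ∎

### 4.2. Sweeping a slab

Divide $\sigma$ by *lines* $a=\tau_0<\dots<\tau_m=b$ into subslabs $\sigma_t=(\tau_t,\tau_{t+1}]$ for $0\le t<m$. Consider a state $(D,Z)$ of $\sigma$ of weight $K$. Assume that it includes, for each $t$, a state $(D_t,Z_t)$ of $\sigma_t$ of weight $d_t$. A run is *born on line $t$* if the earliest gate carrying one of its stubs lies in $\sigma_t$.

Let $U_\tau$ be the component of the root in $R[>\tau]$. The letters at time $\tau$ are

- the wires of $R$ that enter $U_\tau$ from gates $\le\tau$, and
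- the stubs at gates of $U_\tau$ whose runs have been born.

The letters in one face of $U_\tau$, read along its boundary, form a ring.

We obtain a ring program $\Pi$ as follows. It starts with the wires from gates $\le a$, all with value $?$. For $t=0,\dots,m-1$, it first inserts the letters born on line $t$. These are the *new* letters of the line, and the others are *old*. It then processes the gates $v\in\sigma_t$ in order.

If $v\notin U_{v-1}$, nothing changes. Otherwise $v$ is *visited*, and it has one or two wires into $U_v$.

- **One wire.** This wire is a bridge that attaches the part $U_{v-1}\setminus U_v$. Delete all letters entering this part, except the inputs of $v$. The inputs lie in the same face as the bridge, and if there are two, they are adjacent and we combine them. The remaining letter is the outgoing wire.
- **Two wires.** Then $v$ has a single input, and removing $v$ merges two faces. Duplicate the input letter, which gives $v$ its value. If the other face has a ring, splice it between the two copies.

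The predecessors of $v$ in $D$ are either neutral or represented by its stub. Hence every known value computed by $\Pi$ is correct. The program can be constructed in logarithmic space by connectivity tests and face traversals.

A *block* is a maximal consecutive sequence of new letters of equal value. Inserting a block takes one creation, some duplications, and at most one splice.

**Lemma 4.3.** *After the insertion on line $t$, the number $q_t$ of rings is at most $m+d_t$, and there are at most $2(K+m)$ blocks.*

*Proof.* Put $U=U_{\tau_t}$. The graph $G[\le\tau_t]$ has at most $m$ components, so at most $m$ faces of $U$ contain one of its gates.

Let $f$ be another face with a ring. Its letters are stubs. Take the run of one of them, which lies in $f$, and let $g$ be its earliest gate. Since the run has been born and $f$ contains no gate $\le\tau_t$, we have $g\in\sigma_t$.

Starting at $g$, use (F) to follow predecessors in $D\setminus D_t$ until the current gate is forced by $D_t$. These predecessors lie in $f$, and hence in $\sigma_t$. They are not sources, because $D_t$ contains the sources of $\sigma_t$. They also belong to the residual $R_t$ of $(D_t,Z_t)$, since $g\in R\subseteq R_t$.

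Thus $f$ contains a stub of $(D_t,Z_t)$. As $U\subseteq R_t$, each run of that state lies in a single face of $U$. There are therefore at most $d_t$ such faces $f$.

For the blocks, consider the following figures:

- the stars born on line $t$;
- the components of the union of $R[\le\tau_t]$, its wires into $U$, and the stars born earlier.

Following predecessors shows that each of these components contains a star or a whole component of $G[\le a]$. So there are at most $K+m$ figures. They are disjoint, avoid $U$, and contain all letters. Lemma 2.2(a) gives the bound. ∎

Processing $\sigma_t$ creates no rings, so it involves at most $q_t$ splices.

## 5. The Reduction Step

We keep the notation of Section 4.2 and put $d=\sum_t d_t$. The following lemma is the heart of the algorithm. It reduces the weight by a large factor, up to an error that depends on the weights of the subslabs.

**Lemma 5.1.** *There is a stage, with queries of size $m^{O(1)}$, that turns the given state of $\sigma$ into a state of weight at most $C(K/m^2+m^5d)$. Here $C$ is an absolute constant.*

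The stage computes a set $F\subseteq R\cap\sigma$ of gates that are forced by $D\cup F$, together with their values. Call a gate $v>a$ *live* if it lies in the component of the root in $(R-F)[\ge v]$. Live gates of $\sigma$ are visited by $\Pi$. The output is
$$D'=D\cup F,\qquad Z'=\{v\in(a,N]: v\text{ is not live}\}.$$
We have $D'\subseteq Z'$ and $Z\subseteq Z'$. A predecessor $u>a$ of a live gate is either in $D'$ or live. Hence $(D',Z')$ is a state. Let $R'$ be its residual.

If $K\le m^9$, then $\Pi$ has $m^{O(1)}$ creations by Lemma 4.3. We evaluate it through Lemma 3.1 and let $F$ consist of the gates that receive a known value. Every visited gate forced by $D'$ is then in $F$, so the new weight is zero.

From now on assume $K>m^9$. Each line has at most $4K$ blocks. Put
$$k=m^4,\qquad q=\sum_tq_t\le m^2+d,\qquad w=3q+4mK/k.$$

### 5.1. Cells

On line $t$, after the insertion, choose at most $q_t+4K/k$ gaps, at least one on each ring. Choose them so that each arc between consecutive chosen gaps meets at most $k$ blocks.

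Start an A-track in every chosen gap. Also start one in both gaps formed by each splice that occurs while gates are processed. When new letters are inserted into a gap, its tracks move to the first of the resulting gaps.

The gaps that hold a track on line $t$ divide its rings into arcs, called *cells*. There are at most $w$ tracks in total, so each line has at most $w$ cells. Cells can be computed in logarithmic space by following single tracks.

While $\sigma_t$ is processed, every letter has a cell of line $t$ as its *origin*. Initially this is the cell that contains it. Duplicates keep their origin. A disjunction takes the origin of its second argument, and a conjunction that of its first.

By the rules for A-tracks, every gap between letters of different origin holds a track. Hence all old letters in a cell of line $t+1$ have the same origin. We call it the *parent* of that cell.

### 5.2. Local evaluations

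For each cell $c$ on line $t$, we define a three-valued *local evaluation* of $\sigma_t$. It may be *stopped* before it reaches the next line. Its input is as follows.

- New letters in $c$ have their true values.
- If $c$ has a parent whose evaluation was not stopped, old letters in $c$ have the values they had at the end of that evaluation.
- All other letters, on all rings, have value $?$.

Now execute the instructions for $\sigma_t$. All known letters, and all letters of origin $c$, stay on one ring, the *active* ring. At a splice that involves the active ring, the *contact letter* is the letter of the active ring just before the cut. We stop immediately before the first splice whose contact letter is known or has origin $c$.

Let $F$ be the set of gates that receive a known value in some local evaluation. Every known letter is a stub or a wire from $F$. So the gates of $F$ are forced by $D\cup F$, as required.

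**Lemma 5.2.** *The set $F$ and its values can be computed by a stage with queries of size $m^{O(1)}$. In the input of each local evaluation, the known letters form $O(km)$ consecutive sequences of equal value.*

*Proof.* Let $c_0,\dots,c_j=c$ be the longest chain in which each $c_i$ with $i<j$ is the parent of $c_{i+1}$ and is not stopped. We simulate these evaluations by one program that keeps only the active ring.

The program starts with the input of $c_0$, which has at most $k$ known blocks separated by $?$. Instead of splicing in another ring, it duplicates the contact letter the appropriate number of times. Until the evaluation stops, this is exact, because the contact letter and the whole other ring have value $?$. On each further line, the program inserts the at most $k$ blocks of the next cell. It then replaces everything outside that cell by copies of one $?$.

This program has $O(km)$ creations. Lemma 3.1 gives the second claim, and it lets us find any value with two queries of size $m^{O(1)}$. Testing the splices in order finds the stopping time.

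To find $c_0$, begin at the earliest ancestor of $c$ and move up its chain of ancestors. Store only the line on which the current simulation started, and restart on the next line whenever an evaluation stops. This takes logarithmic space. ∎

The next lemma says that little information passes from a cell to cells other than its children.

**Lemma 5.3.** *If the evaluation of $c$ is not stopped, then at its end the known letters of origin other than $c$ form at most two consecutive sequences of equal value.*

*Proof.* We show that the active ring can always be read as $yz$, where $y$ consists of the letters of origin $c$ and the values of $z$ are nonincreasing. Initially $z$ has only values $?$. Duplications, deletions, and combinations inside $y$ or $z$ preserve the property.

Combining the last letter of $y$ with the first letter of $z$ either raises the first letter of $z$ (for $\vee$) or removes it (for $\wedge$). Combining the last letter of $z$ with the first letter of $y$ either removes the last letter of $z$ (for $\vee$) or lowers it (for $\wedge$). If $y$ is empty and the two ends of $z$ are combined, put a disjunction at the front and a conjunction at the back.

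Finally, a splice that does not stop the evaluation inserts values $?$ directly after a $?$ of $z$. Thus $z$ always has the form $1^*\,?^*\,0^*$. ∎

We call these at most two sequences the *spills* of $c$.

### 5.3. Counting the remaining runs

We cover the stubs of the new state by few disjoint monochromatic figures, and then apply Lemma 2.2(a).

**Ports.** Draw only $R$ and its stubs. For $0\le t<m$, choose thin closed neighbourhoods $\Delta_t$ of $U_{\tau_t}$, each in the interior of the previous one. The boundary $\partial\Delta_t$ has one closed curve in each face of $U_{\tau_t}$. It meets each letter of line $t$ once and meets no other wire.

Let the new letters of line $t$ start on $\partial\Delta_t$. Where a letter meets $\partial\Delta_t$, insert a vertex, its *port*. Ports of new letters act as sources, and the other ports are copy gates. The *tail* of a letter is the last gate or port from which it came.

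*Mark* the gates of $F$, and mark every port whose letter is known in the input of its cell. In particular, ports of new letters are marked. A letter that is known in a local evaluation has a marked tail. A port or a live gate of $\sigma$ is *pending* if it is unmarked and its value is determined by its marked predecessors.

**Blobs.** Fix $t$, and form the union of:

- the marked ports of line $t$, the marked gates of $\sigma_t$, and the wires between such vertices of equal value;
- the arcs of $\partial\Delta_t$ between consecutive marked ports of equal value in one cell;
- for each pending gate of $\sigma_t$ or pending port of line $t+1$, its incoming wires from marked vertices of its value. Two such wires are joined just before the pending vertex, which is itself omitted.

The components of this union are called *blobs*. They are monochromatic and avoid $R'$. A blob is *open* if it leads to a pending vertex, and it *meets* a cell if it contains one of that cell's ports. Every blob meets a cell, since every marked gate has a marked predecessor of its value.

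Let $W$ be the component of the root in $U_{\tau_t}-(F\cap\sigma_t)$, extended along the old letters of line $t+1$ to their ports. It is connected and disjoint from the blobs. It contains all pending vertices under consideration.

For the purpose of counting, discard everything outside $\Delta_t$. Draw there a *hub* for each cell, joined to its ports, and a *centre* for each ring, joined to the hubs of its cells. The drawing remains plane. There are three kinds of open blobs.

*(i) The blob meets at least two cells.* It is then adjacent to two hubs and to $W$. Contract $W$ and each such blob. By Lemma 2.2(b), there are at most $2(w+1)$ blobs of this kind.

*(ii) The blob meets only one cell, and that cell is stopped.* By Lemma 5.2, a cell meets $O(km)$ blobs. We show that only $O(q_t)$ cells have a blob of this kind.

There are at most $2q_t$ possible contact letters, two for each splice. Each has one origin, and its tail lies in at most one blob. Hence at most $4q_t$ cells $c$ are stopped by a letter of origin $c$, or by a letter whose tail lies in a blob that meets only $c$.

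Every remaining cell $c$ is stopped by a letter that is known in its evaluation. The tail of this letter lies in a blob $B$ that meets $c$ and some other cell. There are at most $2q_t$ possibilities for $B$.

Contract the hub of $c$ together with one open blob that meets only $c$. The resulting vertex is adjacent to a centre, to $B$, and to $W$, and these sets are disjoint from all the contracted ones. By Lemma 2.2(b), at most $2(3q_t+1)$ cells remain. Altogether there are $O(km\,q_t)$ blobs of this kind.

*(iii) The blob meets only one cell $c$, and $c$ is not stopped.* Every marked gate is determined by marked predecessors of its own value, and these lie in its blob. By induction, the evaluation of $c$ knows all vertices of the blob. It therefore also computes a known value for any pending vertex to which the blob leads.

That vertex cannot be a gate, since it would belong to $F$. It cannot be a port whose letter has origin $c$, since it would be marked. So it is the port of a letter in a spill of $c$.

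Join the letters of each spill by an arc just outside $\Delta_{t+1}$, and include their wires back to their tails. These arcs cross no other letters, because a spill is consecutive among the old letters and the new letters start on $\partial\Delta_{t+1}$. They join only blobs of equal value. By Lemma 5.3, the blobs of this kind now lie in at most $2w$ figures.

Thus all open blobs of $\sigma_t$ lie in $O(w+km\,q_t)$ disjoint monochromatic figures that avoid $R'$. Figures for different $t$ are separated by the curves $\partial\Delta_t$.

**Reaching the stubs.** Let $g\in R'\cap\sigma$ be forced by $D'$. Then $g$ is live. Its value is determined by input letters of that value which are stubs of $R$ or wires from $F$. If all these letters have marked tails, then $g$ is pending, and a figure already contains its stub.

Otherwise, one of these letters has an unmarked port as its tail. Follow the letter backwards through unmarked ports until the preceding vertex is marked. This must happen, since the letter starts at a gate of $F$ or at the port of a new letter. The last unmarked port reached is pending. Extend its figure along the letter to $g$.

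The extension passes only through unmarked ports. It therefore meets no other figure, and it avoids $R'$.

All stubs of the new state are now covered. By Lemma 2.2(a), its weight is
$$O(mw+kmq)=O(m^2K/k+kmq)=O(K/m^2+m^7+m^5d).$$
Since $K>m^9$, the middle term is at most the first. This proves Lemma 5.1. ∎

## 6. The Evaluation Algorithm

It remains to apply the reduction step at all scales without nesting it too deeply.

### 6.1. Pipelining

Let $r\le\log_2N$ and $m=2^{\lceil(\log_2N)/r\rceil}$. Assume that $m\ge\max(\log_2N+1,\,2C,\,4)$. Append copy gates to the output so that $N=m^r$. This increases the size only polynomially, and every prefix still has at most $m$ components.

The slabs of *level* $i$ are the intervals $(\ell m^i,(\ell+1)m^i]$. Each slab of positive level has $m$ subslabs $\sigma_t$ on the level below. We define states $X(\sigma,j)$ as follows.

- If $j=0$ or $\sigma$ has level $0$, both components of $X(\sigma,j)$ are the set of sources in $\sigma$.
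- Otherwise, $X(\sigma,j)$ is the result of applying Lemma 5.1 to
$$X(\sigma,j-1)\ \cup\ \bigcup_t X(\sigma_t,j).$$

Let $f(i,j)$ be the largest weight of $X(\sigma,j)$ on level $i$. Then $f(0,j)=0$ and $f(i,0)\le m^i$. By Lemma 4.2(a), the union above has weight at most $2f(i,j-1)$. Lemma 5.1 gives
$$f(i,j)\le\frac{2C}{m^2}f(i,j-1)+Cm^6f(i-1,j)\le\frac1m f(i,j-1)+m^7f(i-1,j).$$
By induction,
$$f(i,j)\le m^{8i}(2/m)^j.$$
Since $2/m\le m^{-1/2}$, we get $f(r,16r+1)=0$. By Lemma 4.2(b), the state $X((0,N],16r+1)$ contains the value of the circuit.

Every call in the definition of $X$ decreases the level or the index $j$. So at most $17r+1$ stages are nested, each with queries of size $m^{O(1)}\le n^{c/r}$ for an absolute constant $c$. If the queries are answered in space $S(n^{c/r})$, the whole evaluation takes space
$$O(r)\cdot\bigl(\log n+S(n^{c/r})\bigr).\tag{2}$$

### 6.2. The space bounds

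*Proof of Theorem 1.* Evaluate circuits below a suitable constant size directly. Otherwise put $\lambda=\log_2\log_2n$ and $r=\lceil2^{\sqrt\lambda}\rceil$, and answer the queries recursively. The conditions on $r$ and $m$ hold for large $n$.

Write the resulting space bound as $S(n)=g(\lambda)\log_2n$, taking $g$ nondecreasing. By (2), there are constants $C_1,C_2$ with
$$g(\lambda)\le C_1\Bigl(2^{\sqrt\lambda}+g\bigl(\lambda-\sqrt\lambda+C_2\bigr)\Bigr).$$
For large $\lambda$, the square root of $\lambda-\sqrt\lambda+C_2$ is at most $\sqrt\lambda-1/4$. Choose $B\ge1$ with $2^{B/4}\ge2C_1$, and choose $A\ge2C_1$ large enough for the base cases. Induction gives $g(\lambda)\le A\,2^{B\sqrt\lambda}$. ∎

*Proof of Theorem 2.* Choose a constant $r>2c/\varepsilon$. Each query can now be written down and evaluated gate by gate in space $O(n^\varepsilon)$. A constant number of stages is nested, and each runs in polynomial time apart from its calls. The total time is polynomial. ∎

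### 6.3. Path checking

We use the following result of [KF12, Sections 3 and 4]. Fix a path and an operator of LTL with past and bounds, with bounds truncated to the length of the path. For a binary operator, also fix the truth values of one argument. Then one can construct in logarithmic space a monotone planar transducer circuit that maps the truth values of the remaining argument to those of the result. Compositions of these transducers are planar. Their explicit definitions also provide a topological order.

*Proof of Theorem 3.* Put the formula into positive normal form, which preserves its Strahler number.

Strahler numbers can be computed in space $O((h+1)\log n)$. Indeed, a formula has number at least $j+1$ exactly if it has a binary subformula both of whose arguments have number at least $j$.

Walk from the top of the formula to a literal, always entering an argument of largest Strahler number. Every argument beside this path has number less than $h$. Given their truth values, the transducers along the path compose to one planar circuit of polynomial size. It computes the truth value of the formula at any chosen position.

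Evaluate this circuit by Theorem 1 or Theorem 2, and compute the truth values of the side arguments recursively on demand. The recursion has depth at most $h+1$, which gives both bounds. ∎

## 7. Conclusions

Monotone planar circuits can be evaluated in space $(\log n)^{1+o(1)}$, wherever their constants lie. The planar evaluation step used in path checking therefore costs barely more memory than following a pointer.

Several questions remain. We have not shown that MPCVP is in $\mathsf L$: recurrence (2) loses a constant factor at every level, and these losses produce the factor $2^{O(\sqrt{\log\log n})}$. The algorithm also uses the topological order of its input, and it would be useful to handle unsorted gate lists in the same space. Finally, the Strahler number of a formula can be logarithmic, in which case Theorem 3 gives space $(\log n)^{2+o(1)}$. We do not determine the exact complexity of unrestricted LTL path checking. Our results show that any need for substantially more than logarithmic space must come from the branching of the formula.
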